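\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Minimality of the Kelvin cell]{The Kelvin cell is the isoperimetric fundamental domain of the body-centred cubic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Kelvin's tetrakaidecahedron has least perimeter among all measurable fundamental domains of the body-centred cubic lattice, and that it is the only minimizer up to translations. Nothing is assumed on the shape, the topology or the number of neighbours of the competitors. The Kelvin cell remains the only minimizer, up to isometries, when the lattice varies with fixed covolume in a neighbourhood of the body-centred cubic one. The proof rests on a weighted count of crossings along four families of closed geodesics, which reduces a partition problem with infinitely many phases to an anisotropic problem with two phases.
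\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the sets of least perimeter that tile $\R^3$ under the translations of a lattice. As in \cite{cn}, we call them \emph{isoperimetric fundamental domains}. We determine them for the body-centred cubic (BCC) lattice.

Existence and regularity of such domains were established by Choe \cite{choe} for closed $3$-manifolds, and by Cesaroni and Novaga \cite{cn} in a much wider setting. Their shape is known for two-dimensional flat tori \cite{mnpr}, and the regular hexagon is optimal even among non-periodic partitions of the plane \cite{hales}. In space the classical candidate is the cell found by Lord Kelvin in 1887 \cite{kelvin}. It is a truncated octahedron with slightly curved edges and hexagonal faces, it tiles under the BCC lattice, and its area at unit volume is about $5.306$ (see \cite{ks}). Weaire and Phelan \cite{wp} found a better foam with two different shapes of cells. Whether Kelvin's cell is optimal as a fundamental domain is recorded as an open question in \cite[Introduction]{cn} and, with a variable lattice, in \cite[Section 4]{cn2}.

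Recent progress has been confined to convex tiles. After the local results \cite{cn3,song}, the truncated octahedron was shown to have least area among parallelohedra of given volume by Hales and Song \cite{hs} and by Cesaroni and Novaga \cite{cn4}. Novaga and Song \cite{ns} proved the analogous statement for the $24$-cell in $\R^4$. These are finite-dimensional problems, and the Kelvin cell, which is not convex, does not compete in them. To our knowledge, no isoperimetric fundamental domain had been identified for any lattice of dimension three or more.

Our main result, Theorem \ref{main}, states that \emph{the Kelvin cell is the unique isoperimetric fundamental domain of the BCC lattice}. It also states that every fundamental domain of a nearby, non-congruent lattice with the same covolume has strictly larger perimeter. In both statements the competitors are arbitrary measurable sets.

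The main difficulty is that a competitor may touch any number of its translates. The natural tool for partitions, a paired calibration in the sense of Lawlor--Morgan \cite{lm} and Brakke \cite{brakke}, assigns the constant field $v/2$ to the cell with lattice label $v$. This field is too long as soon as $v$ is not one of the fourteen shortest vectors, and the resulting bound is not sharp even for those. We replace it with a Crofton-type count along the closed geodesics parallel to the four diagonals of the cube. A crossing is given a weight which depends in a bounded, nonlinear way on the jump of the label. With the weights of Table \ref{tab}, no face is charged more than its area, and on the faces between even and odd cells a definite anisotropic perimeter is left over.

It remains to minimize this anisotropic perimeter. Steiner symmetrization, a standard device in periodic isoperimetric problems, confines the problem to a box. The anisotropy is degenerate, so we smooth it and pass to the limit in the coordinates given by the Gauss map. The limit is a minimal hexagon meeting the walls of the box at $60^\circ$. We classify these surfaces through their Hopf differential, following the classical method of Schwarz (see \cite{nitsche}), and find that Kelvin's face is the only one in a cube. All the computations can be checked by hand.

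We do not compare the Kelvin cell with tiles of lattices far from BCC. The minimization over all lattices posed in \cite{cn2} is therefore solved here only locally with respect to the lattice.

\smallskip
The paper is organized as follows. Section \ref{secnot} contains the definitions and the main statement. In Section \ref{secred} we carry out the reduction to two phases. In Section \ref{sechex} we study minimal hexagons in a box, and in Section \ref{sectwo} we bound the two-phase energy from below. Section \ref{secmain} completes the proof, including the case of equality.

\section{Notation and setting}\label{secnot}

The BCC lattice is
\[
\Gamma=\{v\in\Z^3:\ v_1\equiv v_2\equiv v_3 \pmod 2\},
\]
and has covolume $4$. A vector of $\Gamma$ is \emph{even} or \emph{odd} according to the parity of its coordinates. We set $U=\{\pm1\}^3$ and $\one=(1,1,1)$. The fourteen vectors of $U\cup\{\pm2e_1,\pm2e_2,\pm2e_3\}$ are called \emph{short}. When the indices $i,j,k$ appear together, they are a permutation of $1,2,3$. For $a\in\R^3$ we write $B(a)=a_1a_2+a_2a_3+a_3a_1$.

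\subsection{Fundamental domains}
Let $A\in SL(3,\R)$. A measurable set $D$ is a fundamental domain of $A\Gamma$ if the cells $D_v=D+Av$, with \emph{labels} $v\in\Gamma$, form a partition of $\R^3$ up to null sets. If $\Per(D)<\infty$, this is a Caccioppoli partition (see \cite[Section 4.4]{afp}). Its interface projects to a rectifiable set $S\subset\R^3/A\Gamma$ with
\[
\Per(D)=2\HH^2(S).
\]
At almost every point of $S$ there are a unit normal $\nu$ and a \emph{jump} $v\in\Gamma\setminus\{0\}$, the increment of the label across $S$ in the direction $\nu$. The pair $(v,\nu)$ is defined up to a common change of sign.

The following known result is needed only for the case of equality. It combines \cite{choe}, or \cite[Proposition 4.1, Theorem 4.9]{cn}, with Taylor's theorem \cite{taylor}.

\begin{theorem}\label{regular}
An isoperimetric fundamental domain of a lattice in $\R^3$ has a bounded open representative. Near each point of the interface, the partition is $C^1$-diffeomorphic and tangent to the one given by a plane, by three half-planes meeting at $120^\circ$, or by the cone over the edges of a regular tetrahedron. The faces are minimal surfaces.
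\end{theorem}

\subsection{The Kelvin cell}
Consider the curvilinear triangle
\[
T=\{\nu\in\mathbb S^2:\ \nu_1,\nu_2,\nu_3\ge\tfrac12\},\qquad\text{with sides } T_i=T\cap\{\nu_i=\tfrac12\}.
\]
Notice that $\nu_i\le1/\sqrt2$ on $T$.

\begin{definition}
A \emph{capillary hexagon} is a compact embedded disc of finite area, minimal in its interior, whose unit normal extends continuously to a two-sheeted branched covering of $T$, and such that $x_i$ is constant on each of the two boundary arcs lying over $T_i$. These two arcs are the \emph{sides of type $i$}.
\end{definition}

We shall see in Proposition \ref{hexagons} that, after a translation, a capillary hexagon $\Sigma$ is inscribed in a box $\prod[0,a_i]$, with one side on each face, and divides it into two congruent parts. Reflecting the part which contains the origin in the coordinate planes, we get a fundamental domain $K(\Sigma)$ of $\diag(a)\Gamma$.

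By Lemma \ref{cube}, exactly one capillary hexagon is inscribed in the unit cube. The corresponding fundamental domain of $\Gamma$ is the \emph{Kelvin cell} $K$. It is the cell described in \cite{kelvin}: it has the symmetries of the cube, six plane four-sided faces and eight minimal six-sided faces, and all its dihedral angles are $120^\circ$.

\begin{theorem}\label{main}
There is a neighbourhood $\mathcal U$ of the identity in $SL(3,\R)$ such that, for every $A\in\mathcal U$ and every fundamental domain $D$ of $A\Gamma$,
\[
\Per(D)\ge\Per(K).
\]
Equality holds if and only if $A$ is a rotation and $D$ is, up to a null set, a translate of $AK$. In particular, the isoperimetric fundamental domains of $\Gamma$ are exactly the translates of $K$.
\end{theorem}

\subsection{An auxiliary norm}
Let $h$ be the support function of the convex body
\[
W=\Big\{\eta:\ |\eta|^2+\sum_i|\eta_i|\le\tfrac14\Big\}=\big\{\eta:\ |\eta+\tfrac u2|\le1\ \text{ for all }u\in U\big\}.
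\]
It is a norm, even in each variable. With $r=(\sqrt2-1)/2$, we have $|\eta|\le r$ on $W$ and $h(e_i)=r$. We also set
\[
\psi(\nu)=1-\tfrac12\,\one\cdot\nu,\qquad O=\{\nu\in\mathbb S^2:\ \nu_1,\nu_2,\nu_3\ge0\}.
\]

\begin{lemma}\label{norm}
The map $\nabla h$ is Lipschitz on $\mathbb S^2$, and $h=\psi$ on $T$. The map $\Pi=\nabla h+\one/2$, restricted to $O$, is the identity on $T$ and sends $O\setminus T$ into $\partial T$. If $N\in T_1$ is not a vertex, then $\Pi^{-1}(N)$ is the arc formed by the directions of $(t,N_2,N_3)$, $0\le t\le\frac12$.
\end{lemma}

\begin{proof}
Since $W$ is strictly convex, $\eta=\nabla h(\nu)$ is the unique maximizer of $\eta\cdot\nu$ on $W$. At this point $2\lambda\nu$ is a subgradient of $|\eta|^2+\sum|\eta_i|$ for some $\lambda>0$, and the second description of $W$ gives $\lambda\le1$. By strong convexity, $|\eta-\eta'|^2\le2\nu\cdot(\eta-\eta')$ for all $\eta'\in W$. Adding two such inequalities we get $|\nabla h(\nu)-\nabla h(\nu')|\le|\nu-\nu'|$. For $\nu\in O$ the subgradient condition reads $\Pi_i(\nu)=\max\{\lambda\nu_i,\frac12\}$, where $\lambda$ is fixed by $|\Pi(\nu)|=1$. The other assertions follow from this formula.
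\end{proof}

We denote by $\mathcal E(A)$ the class of sets $E\subset\R^3$ which are invariant under $2A\Z^3$ and satisfy $E+A\one=\R^3\setminus E$, up to null sets. For such sets, $\Per_h(E)$ is the integral of $h(\nu)$ over the reduced boundary of $E$ in the torus $\R^3/2A\Z^3$.

\section{Reduction to a two-phase problem}\label{secred}

If $D$ is a fundamental domain of $A\Gamma$, the union $E_D$ of the even cells belongs to $\mathcal E(A)$. The next estimate is the key step of the paper.

\begin{proposition}\label{key}
Let $A\in SL(3,\R)$ be sufficiently close to the identity. Then every fundamental domain $D$ of $A\Gamma$ with finite perimeter satisfies
\begin{equation}\label{eqkey}
\Per(D)\ge4\tr A^{-1}+\Per_h(E_D).
\end{equation}
If equality holds, then almost everywhere on $S$
\begin{equation}\label{allowed}
\text{either}\quad (v,\nu)=\pm(2e_i,e_i)\ \text{ for some $i$,}\qquad\text{or}\quad v\in U\ \text{ and }\ v_i\nu_i\ge\tfrac12\ \text{ for all $i$}.
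\end{equation}
\end{proposition}

\subsection{The weights}
For $u\in U$ and $v\in\Gamma\setminus\{0\}$ we define a weight $w(u,v)$ by Table \ref{tab}. It depends only on the \emph{type} $(|v|^2,u\cdot v)$, so it is invariant under the symmetries of the cube. We call the pair $(u,v)$ \emph{principal} if $v$ is short and $u\cdot v>0$. For principal pairs, $w(u,v)=20\,u\cdot v$.

\begin{table}[ht]
\[
\begin{array}{c|cccccccc}
v\text{ odd}&(3,3)&(3,1)&(3,-1)&(11,5)&(11,3)&(11,1)&(19,5)&\text{other}\\ \hline
w&60&20&11&38&32&22&38&27
\end{array}
\]
\[
\begin{array}{c|ccccc}
v\text{ even}&(4,2)&(8,4)&(8,0)&(12,2)&\text{other}\\ \hline
w&40&49&28&38&33
\end{array}
\]
\caption{The weight $w(u,v)$ as a function of $(|v|^2,u\cdot v)$.}\label{tab}
\end{table}

The first lemma says that every closed geodesic collects enough weight.

\begin{lemma}\label{paths}
If $v^1,\dots,v^n\in\Gamma\setminus\{0\}$ have sum $u\in U$, then $\sum_l w(u,v^l)\ge60$.
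\end{lemma}

\begin{proof}
The case $n=1$ is clear. If $n=2$, one term is odd and the other is even. The total is then at least $27+33$, unless one term has type $(3,1)$, $(3,-1)$, $(11,1)$ or $(8,0)$. In these cases the other term has type $(4,2)$, $(8,4)$, $(12,2)$ or $(11,3)$ respectively, and the total is $60$.

Let $n\ge3$. Call \emph{light} the terms of type $(3,-1)$, and \emph{heavy} the others. Heavy terms weigh at least $20$, and those with $u\cdot v\ge2$ weigh at least $27$. Since $\sum u\cdot v^l=3$, there is a heavy term. If there are three, or two together with two light terms, we are done. Three cases remain.

\emph{Two heavy terms and one light term.} If a heavy term has type $(3,1)$, the other one is $u+f-f'$ with $f,f'$ of type $(3,1)$. It has type $(3,3)$ or $(11,3)$, so the total is at least $11+20+32$. Otherwise both heavy terms weigh at least $22$, and one has $u\cdot v\ge2$, so the total is at least $11+22+27$.

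\emph{One heavy term and two light terms.} The heavy term is $u+f+f'$ with $f,f'$ of type $(3,1)$. It has type $(11,5)$ or $(19,5)$, and the total is $22+38$.

\emph{One heavy term and at least three light terms.} The heavy term has $u\cdot v\ge6$, and the total is at least $33+27$.
\end{proof}

For a short vector $z$ let $V_z=\{u\in U:\ u\cdot z>0\}$. If $\xi\in\R^3$ is not orthogonal to any element of $U$, then $\{u\in U: u\cdot\xi>0\}$ is one of these fourteen sets. Indeed, for $\xi_1\ge\xi_2\ge\xi_3\ge0$ it is $V_{2e_1}$ or $V_\one$, according to the sign of $\xi_1-\xi_2-\xi_3$. Each $V_z$ contains one vector from each pair $\pm u$, and
\begin{equation}\label{frame}
\sum_{u\in V_z}u=2z,\qquad\sum_{u\in V_z}u\otimes u=4I,\qquad\text{hence}\quad\Big|\sum_{u\in V_z}t_uu\Big|^2\le4\sum_{u\in V_z}t_u^2 .
\end{equation}
The second lemma says that no face is overcharged.

\begin{lemma}\label{loads}
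Let $v\in\Gamma\setminus\{0\}$, let $z$ be short, and set $P=\sum_{u\in V_z}w(u,v)u$. If $z\ne v$, then
\[
\Big|\frac P{160}\Big|<1\quad\text{for $v$ even},\qquad\max_{\eta\in W}\Big|\frac P{160}+\eta\Big|<1\quad\text{for $v$ odd}.
\]
\end{lemma}

\begin{proof}
Let $v$ be even. If $|v|^2=8$, two elements of $V_z$ are orthogonal to $v$, and \eqref{frame} gives $|P|^2\le8(49^2+28^2)=25480<160^2$. Otherwise the four weights are at most $40$, and they are not all equal to $40$ because $z\neq v$. Again $|P|<160$.

Let $v$ be odd. Since $160r<33.14$, the conclusion holds whenever $|P|^2\le16000$. If $|v|^2\notin\{3,11\}$, at most one weight differs from $27$, and $|P|^2\le4(38^2+3\cdot27^2)=14524$.

If $|v|^2=11$ we may take $v=(3,1,1)$. Then $P=54z+\sum_{u\in V_z}t_uu$, where the only nonzero coefficients are
\[
t_{(1,1,1)}=11,\qquad t_{(1,-1,1)}=t_{(1,1,-1)}=5,\qquad t_{(1,-1,-1)}=-5.
\]
For $z\in U$ we get $|P|\le54\sqrt3+28<122$. For $z=2e_1,-2e_1,2e_2,-2e_2$ the vector $P$ is
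\[
(124,16,16),\qquad(-108,0,0),\qquad(16,124,6),\qquad(0,-108,10)
\]
respectively, and $z=\pm2e_3$ is symmetric to $z=\pm2e_2$. In all cases $|P|^2\le15888$.

Finally let $v=\one$. If $\one\notin V_z$, the weights are at most $27$ and $|P|\le108$. Otherwise, up to permutations, either $z=(1,1,-1)$ and $P=(80,80,18)$, or $z=2e_1$ and $P=(111,49,49)$. Using $|\eta|^2\le\frac14-\sum|\eta_i|$ and $|\eta_i|\le r$, we find
\[
|P+160\eta|^2\le|P|^2+6400+320\,r\sum_i(|P_i|-80)_+ .
\]
The right-hand side is $19524$ in the first case, and less than $17123+6400+66.3\cdot31<25579$ in the second. Both numbers are smaller than $160^2=25600$.
\end{proof}

\subsection{Counting crossings}

\begin{proof}[Proof of Proposition \ref{key}]
We first adapt the weights to $A$. Given $\delta\in(0,1)$, let
\[
w_A(u,v)=\begin{cases}20\,u\cdot A^{-1}v&\text{if $(u,v)$ is principal,}\\ w(u,v)+\delta&\text{otherwise,}\end{cases}
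\qquad P_A(v,z)=\sum_{u\in V_z}w_A(u,v)\,Au .
\]
By \eqref{frame}, $P_A(v,v)=80v$ for every short $v$. Only finitely many quadruples of weights occur in Lemma \ref{loads}. We can thus fix $\delta$ so that its strict inequalities hold for $P_A$, for all $A$ near the identity. We also take $A$ so close to the identity that $|w_A-w|\le\delta/5$ on principal pairs. Then
\begin{equation}\label{pathsA}
v^1+\dots+v^n=u\quad\Longrightarrow\quad\sum_lw_A(u,v^l)\ge20\,u\cdot A^{-1}u .
\end{equation}
Indeed, if all pairs are principal, equality holds by linearity. Otherwise we use that the right-hand side is at most $60+\delta/5$. The left-hand side is at least $66$ if $n\ge6$, and at least $60+\delta-4\delta/5$ if $n\le5$, by Lemma \ref{paths}.

Fix $u\in V_\one$. By the slicing theory of sets of finite perimeter \cite[Section 3.11]{afp}, for almost every $x$ the segment from $x$ to $x+Au$ crosses the interface finitely many times, and the jumps in the direction of travel add up to $u$. We integrate \eqref{pathsA} over $x\in\R^3/A\Gamma$, which has volume $4$. By the area formula,
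\[
\int_Sw_A(u,v)\,Au\cdot\nu\,d\HH^2\ge80\,u\cdot A^{-1}u,
\]
where $(v,\nu)$ is oriented so that $Au\cdot\nu\ge0$. Now we sum over the four vectors $u\in V_\one$. Since $w_A(-u,-v)=w_A(u,v)$, we obtain, with either orientation,
\begin{equation}\label{crofton}
\int_S\frac{P_A(v,z)}{160}\cdot\nu\,d\HH^2\ge2\tr A^{-1},
\end{equation}
where at each point $z$ is chosen so that $Au\cdot\nu\ge0$ for all $u\in V_z$.

The integrand is at most $1$ where $v$ is even, and at most $1-h(\nu)$ where $v$ is odd. For $z\ne v$ this holds strictly, by our choice of $\delta$. For $z=v$ it follows from $P_A/160=v/2$ and the definition of $W$. The reduced boundary of $E_D$ in $\R^3/2A\Z^3$ covers twice the part of $S$ where $v$ is odd. Multiplying \eqref{crofton} by $2$, we get \eqref{eqkey}.

In case of equality, $z=v$ almost everywhere. If $v$ is even, then $\nu=v/2$. If $v$ is odd, then $\nu=v/2+\eta$ for some $\eta\in W$. Changing the sign of $v_i$ cannot increase $|v/2+\eta|=1$, so $v_i\eta_i\ge0$. This gives \eqref{allowed}.
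\end{proof}

\subsection{Symmetrization}

\begin{lemma}\label{steiner}
Let $g$ be a norm which is even in each variable, and let $A$ be upper triangular with positive diagonal $a$. For every $E\in\mathcal E(A)$ there is $E^*\in\mathcal E(\diag a)$ with $\Per_g(E^*)\le\Per_g(E)$, whose characteristic function is even in each $x_i$ and nonincreasing for $x_i\in[0,a_i]$.
\end{lemma}

\begin{proof}
The lines parallel to $e_1$ are circles of length $2a_1$ in $\R^3/2A\Z^3$. Let $\ell(x_2,x_3)$ be the length of the section of $E$, and replace this section with the arc of equal length centred at $x_1=0$. The new set belongs to $\mathcal E(A')$, where $A'$ is obtained from $A$ by replacing the first row with $(a_1,0,0)$.

The perimeter does not increase, by the usual argument. For a polyhedral set with no face parallel to $e_1$, a circle that meets the boundary $2n\ge2$ times contributes at least $g(2n,\nabla\ell)\ge g(2,\nabla\ell)$, by the triangle inequality and the symmetries of $g$. After symmetrization it contributes exactly $g(2,\nabla\ell)$. The general case follows by approximation and lower semicontinuity.

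The second column of $A'$ is $a_2e_2$, so we can repeat the operation in the direction $e_2$, and then in the direction $e_3$. Each step preserves the symmetry and monotonicity already obtained.
\end{proof}

\section{Capillary hexagons}\label{sechex}

\subsection{Classification}
Let $\DD$ be the open unit disc, with variable $\zeta$, and write $\zeta=e^{\ii\theta}$ on its boundary. Set $\omega_1=1$, $\omega_2=e^{2\pi\ii/3}$, $\omega_3=e^{-2\pi\ii/3}$, and let $C_i$ be the shorter open arc between $\omega_j$ and $\omega_k$. Let $N:\overline\DD\to T$ be the angle-preserving homeomorphism with $N(C_i)\subset T_i$. By its uniqueness, permutations of the coordinates correspond to symmetries of the triangle $\omega_1\omega_2\omega_3$. Since $T$ is bounded by circular arcs, $N$ extends conformally across each $C_i$. Near $\omega_i$ we have $|N_\zeta|\asymp|\zeta-\omega_i|^{\gamma-1}$, where $\pi\gamma=\arccos\frac13$ is the angle of $T$.

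We say that a harmonic map $X$ from an open subset of $\DD$ to $\R^3$ is \emph{admissible} if
\begin{equation}\label{weier}
X_\zeta=\varphi\,\frac{N_{\bar\zeta}}{|N_\zeta|^2}
\end{equation}
for some function $\varphi$. This is the Weierstrass representation. The vector $N_{\bar\zeta}/|N_\zeta|^2$ and the Hopf differential $\varphi=X_\zeta\cdot N_\zeta$ are holomorphic, and nonconstant admissible maps are the branched minimal surfaces with normal $N$. Admissibility is preserved by sums and by locally uniform limits.

\begin{lemma}\label{hopf}
Let $\tau\in\overline\DD$. Let $X$ be admissible on $\DD\setminus\{\tau\}$, and either single-valued or changing sign under continuation around $\tau$. Assume that $X$ has finite Dirichlet integral, and that each $X_i$ has locally constant boundary values on $C_i\setminus\{\tau\}$. In the first case $X$ is constant. In the second case $\tau\in\DD$ and, for some $c\ge0$,
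\begin{equation}\label{phi}
\varphi^2=\frac{-c^2}{(\zeta^3-1)^2(\zeta-\tau)(1-\bar\tau\zeta)} .
\end{equation}
\end{lemma}

\begin{proof}
By reflection, $X_i$ extends across $C_i\setminus\{\tau\}$. There $\partial_{\bar\zeta}N_i\ne0$, so $\varphi$ and $X$ extend as well. Along $C_i$ the vector $X_\theta$ is orthogonal to $N$ and $e_i$, hence parallel to $N_\theta$. By \eqref{weier} this means that $\zeta^2\varphi$ is real, and then
\begin{equation}\label{speed}
X_\theta=-\frac{2\zeta^2\varphi}{|N_\theta|^2}\,N_\theta .
\end{equation}
Thus $\varphi\,d\zeta^2$ extends by reflection to the Riemann sphere, minus the points $\omega_i$, $\tau$, $1/\bar\tau$.

The function $|\varphi|=|X_\zeta||N_\zeta|$ is integrable, so $\varphi$ has at most simple poles at the $\omega_i$. If $\tau$ is not one of these points, $\varphi$ is square integrable near $\tau$. In the first case the singularity at such a $\tau$ is removable. A quadratic differential on the sphere with at most three simple poles vanishes, so $X$ is constant. In the second case $\varphi^2$ has at most simple poles at $\tau$ and $1/\bar\tau$. Since a nonzero quartic differential has degree $-8$, this determines $\varphi^2$ up to a factor. The factor has the stated form because $\zeta^4\varphi^2\ge0$ on the circle.
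\end{proof}

Conversely, let $\tau\in\DD$ and let $H$ be the double cover of $\overline\DD$ branched at $\tau$. Formulas \eqref{weier} and \eqref{phi} with $c=1$ define a minimal immersion $X$ of the interior of $H$, which we normalize to be odd under the exchange of sheets. It is regular at the branch point too, since $\varphi\,d\zeta$ is holomorphic and nonzero there. It is continuous on $H$, because $|X_\zeta|\asymp|\zeta-\omega_i|^{-\gamma}$ near $\omega_i$. We set $\Sigma_\tau=X(H)$. By \eqref{speed}, $X_i$ is constant on the arcs over $C_i$, and
\begin{equation}\label{kernel}
|X_\theta|=m(\theta)\,G_\tau(\theta),\qquad m=\frac2{|\zeta^3-1||N_\theta|},\qquad G_\tau(\theta)=\frac1{|e^{\ii\theta}-\tau|}.
\end{equation}
The function $m$ is integrable, bounded away from zero, and invariant under the symmetries of the triangle. Let $\rho_i=0$ on $C_i$ and $\rho_i=\frac2{\sqrt3}mN_k$ on $C_j$, and define
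\[
b_i(\tau)=\int_{-\pi}^{\pi}\rho_i\,G_\tau\,d\theta,\qquad f_i(\tau)=\frac2{\sqrt3}\int_{C_i}\psi(N)\,m\,G_\tau\,d\theta .
\]

\begin{proposition}\label{hexagons}
The capillary hexagons are the translates of the surfaces $c\,\Sigma_\tau$, with $c>0$ and $\tau\in\DD$. The surface $\Sigma_\tau$ is inscribed in the box $Q=\prod[-b_i/2,b_i/2]$, its sides lie alternately on upper and lower faces, and it divides $Q$ into two parts exchanged by $x\mapsto-x$. Moreover,
\begin{equation}\label{percell}
\Per(K(\Sigma_\tau))=4B(b)+8\int_{\Sigma_\tau}\psi(\nu)\,d\HH^2=4B(b)+4\,b\cdot f .
\end{equation}
\end{proposition}

\begin{proof}
Over $C_j$ the unit tangent is $\pm\frac2{\sqrt3}e_j\times N$. Hence $X_i$ and $X_k$ move strictly monotonically, in opposite directions, and $|\partial_\theta X_i|=\rho_iG_\tau$. At $\omega_i$ both $\zeta^2\varphi$ and $\partial_\theta N_i$ change sign, so by \eqref{speed} $\partial_\theta X_i$ does not. Therefore $X_i$ equals $\pm b_i/2$ on the two sides of type $i$, and is strictly monotone on the two boundary arcs between them. Along a side one coordinate leaves an extreme value and another one reaches an extreme value. As they move in opposite directions, upper and lower faces alternate. By the maximum principle the interior of $H$ is mapped into the interior of $Q$.

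The harmonic function $X_1$ has no critical points, since $N\ne\pm e_1$, and takes each intermediate value twice on $\partial H$. Each intermediate level set is thus a single arc. Its image is tangent to $e_1\times N$, so $X_2$ is strictly monotone along it. Hence $X$ is injective and $\Sigma_\tau$ is a capillary hexagon. It divides $Q$ into two parts $Q^-$, $Q^+$, with $N$ pointing into $Q^+$. The map $x\mapsto-x$ preserves $\Sigma_\tau$ and $N$, so it exchanges these parts.

Conversely, the Gauss map of a capillary hexagon has one branch point $N(\tau)$, and its inverse has two admissible branches. By Lemma \ref{hopf} their sum is constant, and after a translation they are given by \eqref{phi}.

Since $\nu_i>0$, a line parallel to $e_i$ crosses $\Sigma_\tau$ at most once. By symmetry, $Q^-$ therefore meets the face $x_i=b_i/2$ in a set of area $\frac12(b_jb_k-\int_{\Sigma_\tau}\nu_i)$. The boundary of $K(\Sigma_\tau)$ consists of eight copies of $\Sigma_\tau$ and of these three sets, which gives the first equality in \eqref{percell}.

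For the second, let $\eta=N-\one/2$. Since the surface is minimal, Stokes' theorem gives
\[
2\int_{\Sigma_\tau}\psi(\nu)\,d\HH^2=\int_{\partial H}X\cdot(dX\times\eta).
\]
On a side of type $i$ both $dX$ and $\eta$ are orthogonal to $e_i$. The component of $\eta$ along the unit normal $\frac2{\sqrt3}(N-e_i/2)$ of this plane curve is $\frac2{\sqrt3}\psi(N)>0$. As $dX\times N$ is the outer conormal, the integrand equals $\frac{b_i}2\cdot\frac2{\sqrt3}\psi(N)|dX|$. Summing over the six sides we obtain $b\cdot f$.
\end{proof}

\subsection{Hexagons in nearly cubic boxes}

\begin{lemma}\label{cube}
We have $b_1(0)=b_2(0)=b_3(0)$. Conversely, if all the ratios $b_i(\tau_n)/b_j(\tau_n)$ tend to $1$, then $\tau_n\to0$.
\end{lemma}

\begin{proof}
The first claim follows by symmetry. For the second we may restrict, again by symmetry, to $\tau=|\tau|e^{\ii\vartheta}$ with $0\le\vartheta\le\pi/3$. We shall use that
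\begin{equation}\label{rho}
m\le\sqrt3\,\rho_i\le\sqrt2\,m\qquad\text{on }C_j\cup C_k .
\end{equation}
Let $L_i=\int_{C_i}mG_\tau$. As $|\tau|\to1$, $L_1$ stays bounded and $L_3\to\infty$. By \eqref{rho},
\[
\frac{b_2+b_3}{b_1}\le\sqrt2\;\frac{2L_1+L_2+L_3}{L_2+L_3}\longrightarrow\sqrt2<2 .
\]
So the $\tau_n$ stay in a compact subset of $\DD$, and it is enough to show that $b_1>b_3$ for $\tau\ne0$.

The reflection $\theta\mapsto-2\pi/3-\theta$ exchanges $\rho_1$ and $\rho_3$. Hence
\[
b_1-b_3=\int_{-\pi/3}^{2\pi/3}(\rho_1-\rho_3)\,\Delta\,d\theta,\qquad\Delta(\theta)=G_\tau(\theta)-G_\tau(-\tfrac{2\pi}3-\theta).
\]
Here $\Delta>0$ inside the interval of integration, since $\tau$ and $e^{\ii\theta}$ lie on the same side of the axis of reflection. By \eqref{rho}, $\sqrt3(\rho_1-\rho_3)$ is at least $m$ on $(0,2\pi/3)$, and at least $-(\sqrt2-1)m$ on $(-\pi/3,0)$. For $0<t<\pi/3$ we have $G_\tau(t)\ge G_\tau(-t)$, because $\sin\vartheta\ge0$. We also have $G_\tau(-\frac{2\pi}3-t)\le G_\tau(-\frac{2\pi}3+t)$, because $\sin(\frac{2\pi}3+\vartheta)\ge0$. Thus $\Delta(t)\ge\Delta(-t)$ and, $m$ being even,
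\[
\sqrt3\,(b_1-b_3)\ge(2-\sqrt2)\int_0^{\pi/3}m\,\Delta\,d\theta>0.\qedhere
\]
\end{proof}

\begin{lemma}\label{localmin}
The function $R(\tau)=\Per(K(\Sigma_\tau))/|K(\Sigma_\tau)|^{2/3}$ has a strict local minimum at $\tau=0$.
\end{lemma}

\begin{proof}
By \eqref{percell}, $R=4^{1/3}(B(b)+b\cdot f)(b_1b_2b_3)^{-2/3}$. Let $\bar b$ and $\bar f$ be the arithmetic means of the $b_i$ and of the $f_i$, and write $b_i=\bar b(1+\alpha_i)$, $f_i=\bar f(1+\beta_i)$. On the circle,
\[
G_\tau=1+\re(\tau\bar\zeta)+\tfrac14|\tau|^2+\tfrac34\re(\tau^2\bar\zeta^2)+O(|\tau|^3).
\]
Both $\bar b$ and $\bar f$ are integrals of $G_\tau$ against densities invariant under the rotation by $2\pi/3$. Hence $\bar f/\bar b=\kappa+O(|\tau|^3)$ for a constant $\kappa>0$. Since $\sum\alpha_i=\sum\beta_i=0$, we get
\begin{align}
4^{-1/3}R&=\big(3-\tfrac12|\alpha|^2+3\kappa+\kappa\,\alpha\cdot\beta\big)\big(1+\tfrac13|\alpha|^2\big)+O(|\tau|^3)\notag\\
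&=3+3\kappa+(\tfrac12+\kappa)|\alpha|^2+\kappa\,\alpha\cdot\beta+O(|\tau|^3).\label{expansion}
\end{align}
By symmetry, up to errors $O(|\tau|^2)$ we have $\bar b(0)\alpha_i=p\re(\tau\bar\omega_i)$ and $\bar b(0)\kappa\beta_i=-q\re(\tau\bar\omega_i)$, where
\[
p=\frac4{\sqrt3}\int_0^{2\pi/3}mN_2\cos\theta\,d\theta,\qquad q=-\frac2{\sqrt3}\int_{C_1}m\,\psi(N)\cos\theta\,d\theta .
\]
Set $M=\frac4{\sqrt3}\int_0^{\pi/3}m(\frac\pi3+t)\cos t\,dt$. In the integral defining $p$ we pair the angles $\frac\pi3\pm t$, at which $m$ takes the same value. Their cosines add up to $\cos t$; one is positive and the other is at least $-\frac12\ge-\cos t$. Since $\frac12\le N_2\le\frac1{\sqrt2}$, it follows that $p\ge(1-\frac1{\sqrt2})M>0$. On $\partial T$ we have $\psi\le\frac12(1-\frac1{\sqrt2})$, so $q\le p/2$.

Thus $|\alpha|\asymp|\tau|$ and $\kappa\,\alpha\cdot\beta\ge-\frac12|\alpha|^2+O(|\tau|^3)$. By \eqref{expansion}, $R(\tau)\ge R(0)+\kappa|\alpha|^2+O(|\tau|^3)$.
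\end{proof}

\section{The two-phase problem}\label{sectwo}

\begin{proposition}\label{twophase}
If $a$ is sufficiently close to $\one$, there is a capillary hexagon $\Sigma$, inscribed in a box with edges $a_1,a_2,a_3$, such that
\[
\inf\{\Per_h(E):\ E\in\mathcal E(\diag a)\}\ge8\int_\Sigma\psi(\nu)\,d\HH^2 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: smooth approximation.} Let $\mu_\eps$ be a smooth probability measure on $SO(3)$, invariant under conjugation and supported within distance $\eps$ of the identity. Set
\[
h_\eps(\nu)=\int h(Z\nu)\,d\mu_\eps(Z)+\eps|\nu| .
\]
This is a smooth elliptic norm, even in each variable. By Lemma \ref{norm}, $h_\eps\to h$ uniformly on $\mathbb S^2$, and $\eta^\eps:=\nabla h_\eps\to\nabla h$ in $W^{1,1}(\mathbb S^2)$. In particular the infima of $\Per_{h_\eps}$ converge to that of $\Per_h$. Near a compact subset of the interior $T^\circ$, and for $\eps$ small, $h_\eps(\nu)$ is the sum of $(1+\eps)|\nu|$ and a linear function.

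By the direct method $\Per_{h_\eps}$ has a minimizer $E_\eps$ in $\mathcal E(\diag a)$, which we take symmetric and monotone as in Lemma \ref{steiner}. A modification in a small ball, together with the complementary modification in its translate by $a$, gives a competitor. So $E_\eps$ is a local minimizer. In $\R^3$, local minimizers of smooth elliptic perimeters have smooth boundary \cite{ssa}.

We move the origin to the centre of the box $\prod[0,a_i]$, call this box $Q$, and set $\Sigma^\eps=\partial E_\eps\cap Q$. The map $x\mapsto-x$ exchanges the two phases, so it preserves $\Sigma^\eps$ and the outer normal $\nu$. By monotonicity $\nu\in O$ on $\Sigma^\eps$, and by symmetry $\nu_i=0$ on the faces $x_i=\pm a_i/2$.

\smallskip
\emph{Step 2: $\Sigma^\eps$ stays away from the corners of $Q$.} We compare $\Sigma^\eps$ with the plane section $\sum x_i/a_i=0$ of $Q$. For $a=\one$ its $h$-area is $(1-\frac{\sqrt3}2)\frac{3\sqrt3}4<0.175$, while $h(e_i)>0.207$. Since $h_\eps(\nu)\ge h_\eps(e_i)|\nu_i|$, for $a$ close to $\one$ and $\eps$ small we have
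\begin{equation}\label{shadow}
\int_{\Sigma^\eps}\nu_i\,d\HH^2\le\tfrac9{10}\,a_ja_k .
\end{equation}
In particular the areas of the $\Sigma^\eps$ are bounded. Suppose that $\overline{E_\eps}\cap Q$ contains a point very close to $\frac12(a_1,a_2,\pm a_3)$. By monotonicity $E_\eps$ contains nearly all of the bottom face, and so its complement contains nearly all of the top face. This contradicts \eqref{shadow}. The same holds in the other directions. Hence $\Sigma^\eps$ keeps a distance independent of $\eps$ from all the corners, and a corner lies in $E_\eps$ exactly when it has at most one positive coordinate. It follows that $\Sigma^\eps$ crosses two edges of $Q$ parallel to each $e_i$, once each.

\smallskip
\emph{Step 3: the Gauss map.} Both phases are connected in the interior of $Q$, so $\Sigma^\eps$ is connected. The Euler--Lagrange equation is
\begin{equation}\label{el}
\tr\big(D^2h_\eps(\nu)\,d\nu\big)=0 .
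\end{equation}
By translation invariance, $\nu_i$ solves its linearization. It is nonnegative in the slab $|x_i|\le a_i/2$, and equals $1$ on the edges parallel to $e_i$. By the strong maximum principle and Hopf's lemma, on $\Sigma^\eps$ the function $\nu_i$ vanishes only on the faces $x_i=\pm a_i/2$, and $d\nu_i\ne0$ there.

By \eqref{el}, $\det d\nu<0$ wherever $d\nu\ne0$. At a point where $d\nu=0$, the surface differs from its tangent plane, to leading order and in suitable linear coordinates, by a harmonic polynomial of degree at least three \cite{hw}. Such a point is therefore an isolated branch point of $\nu$. Thus $\nu:\Sigma^\eps\to O$ is a branched covering, and a local diffeomorphism along the boundary. It has degree two, because $e_3$ has two preimages. Its fibres are then the pairs $\pm x$, and its only branch point is the origin. Its inverse is a two-valued map $\pm X^\eps$, smooth on $O\setminus\{p_\eps\}$, where $p_\eps=\nu(0)$. In these coordinates \eqref{el} reads
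\begin{equation}\label{closed}
d\eta^\eps_i\wedge dX^\eps_j=d\eta_j^\eps\wedge dX^\eps_i\qquad\text{for all }i,j .
\end{equation}

Along a subsequence $p_\eps\to p\in O$, and we define $\tau\in\overline\DD$ by $N(\tau)=\Pi(p)$. Over compact subsets of $T^\circ$ the surfaces $\Sigma^\eps$ are minimal for $\eps$ small, by Step 1. Identify $T$ with $\overline\DD$ through $N$. The maps $X^\eps$ are then bounded and admissible, so a subsequence converges locally smoothly on $\DD\setminus\{\tau\}$. The limit $\pm X$ is admissible, takes values in $Q$, and has finite Dirichlet integral by the area bound. If $\tau\in\DD$, then $p=N(\tau)$ and $X$ changes sign around $\tau$. Otherwise $X$ has a single-valued branch.

\smallskip
\emph{Step 4: boundary values.} We claim that $X_i$ has locally constant boundary values $\pm a_i/2$ on $C_i\setminus\{\tau\}$. Take $i=1$. Let $Y$ be the intersection of $T$ with a small disc centred on $T_1$, whose closure contains neither $\Pi(p)$ nor a vertex. By Lemma \ref{norm}, $\Pi^{-1}(Y)$ is simply connected and meets $\partial O$ only along $\{\nu_1=0\}$. For $\eps$ small it does not contain $p_\eps$.

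Choose a branch of $X^\eps$ on $\Pi^{-1}(Y)$. On $\{\nu_1=0\}$ we have $\eta^\eps_1=0$ and $X^\eps_1=c$, where $c=\pm a_1/2$ may be assumed independent of $\eps$. By \eqref{closed} the form
\[
\lambda_\eps=(X^\eps_1-c)\,d\eta^\eps_3-X^\eps_3\,d\eta^\eps_1
\]
is closed, and it vanishes along $\{\nu_1=0\}$. Let $\chi$ be smooth with compact support in $Y$, not necessarily zero on $T_1$. By Stokes' theorem,
\[
\int_{\Pi^{-1}(Y)}d(\chi\circ\Pi)\wedge\lambda_\eps=0 .
\]
Since $X^\eps$ is bounded and $d\eta^\eps\to d\Pi$ in $L^1$, we may replace $d\eta^\eps$ by $d\Pi$ with an error tending to zero. Outside $T$ the differential of $\Pi$ has rank at most one, so this region then gives no contribution. In the limit,
\[
\int_Yd\chi\wedge\big((X_1-c)\,d\nu_3-X_3\,d\nu_1\big)=0 .
\]
The form in brackets is bounded, and closed in the interior of $Y$. Applying Stokes' theorem again, we get
\[
\lim_{t\downarrow1/2}\int_{Y\cap\{\nu_1=t\}}\chi\,(X_1-c)\,d\nu_3=0 .
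\]
By Fatou's theorem, the bounded harmonic function $X_1$ has nontangential limits almost everywhere on $Y\cap T_1$, and these must equal $c$. Hence $X_1$ attains the value $c$ continuously there, as claimed.

\smallskip
\emph{Step 5: conclusion.} We can now apply Lemma \ref{hopf}. If $\tau\in\partial\DD$, then $X$ is constant, and by Step 4 it is a corner of $Q$. This contradicts Step 2. Hence $\tau\in\DD$, and $X$ parametrizes a capillary hexagon $\Sigma$ inscribed in $Q$. Finally, $\Per_{h_\eps}(E_\eps)=8\int_{\Sigma^\eps}h_\eps(\nu)$. We restrict this integral to the part of $\Sigma^\eps$ lying over a compact subset of $\DD\setminus\{\tau\}$, let $\eps\to0$, and exhaust $\DD\setminus\{\tau\}$. Since $h=\psi$ on $T$, this proves the inequality.
\end{proof}

\section{Minimality and uniqueness of the Kelvin cell}\label{secmain}

We first identify the minimizers for which \eqref{eqkey} is an equality.

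\begin{proposition}\label{rigid}
Let $D$ be an isoperimetric fundamental domain of $A\Gamma$ satisfying \eqref{allowed}. Then $D$ is a translate of $K(\Sigma)$ for some capillary hexagon $\Sigma$, and $A=\diag(a)$, where $a_1,a_2,a_3$ are the edges of the box of $\Sigma$.
\end{proposition}

\begin{proof}
By Theorem \ref{regular}, \eqref{allowed} holds on every face, up to its boundary. The faces with even jump are thus planar. The three labels around an edge differ by short vectors, so exactly two of them have the same parity, and these differ by $\pm2e_i$ for some $i$. We say that the edge has type $i$. It lies in a plane $x_i=\mathrm{const}$, and along it $|\nu_i|=\frac12$ on the two faces with odd jump. Its tangent $e_i\times\nu$ has nonzero $j$-th component, so no edge is a closed curve. The four labels at a vertex are two even ones differing by $\pm2e_i$ and two odd ones differing by $\pm2e_j$, with $j\ne i$. In particular they are affinely independent.

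We shall use the following remark. Let $\ell$ be a linear form and $d$ a vector such that $d\cdot\nu>0$ for all pairs in \eqref{allowed} with $\ell(v)>0$. By compactness the same holds for all vectors near $d$. Along generic lines with these directions, the value of $\ell$ on the label cannot decrease. Therefore
\begin{equation}\label{mono}
x\in\overline{D_v},\quad x+td\in\overline{D_{v'}},\quad t>0\qquad\Longrightarrow\qquad\ell(v)\le\ell(v').
\end{equation}

\smallskip
\emph{Step 1: distinct vertices have distinct sets of labels.} Suppose that $x$ and $x+d$, with $d\neq0$, have the same four labels. By the symmetry of \eqref{allowed} we may assume $d_1\ge d_2\ge d_3\ge0$. If $d_2=0$, then \eqref{mono} applies with $\ell(v)=v_1$. If $d_2>0$, it applies with $\ell(v)=v_1+v_2$, since $\frac12(d_1+d_2)>d_3/\sqrt2$. In both cases $\ell$ is constant on four affinely independent labels, which is impossible.

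\smallskip
\emph{Step 2: the faces with odd jump.} For $u\in U$ let $F_u=\overline D\cap\overline{D_u}$. At least one of these sets is nonempty, say $F=F_\one$. It is a compact minimal surface with corners, so each of its components has a boundary. The possible third labels along $\partial F$ are
\[
2e_1,\quad\one-2e_2,\quad2e_3,\quad\one-2e_1,\quad2e_2,\quad\one-2e_3,
\]
and two of them differ by a short vector exactly when they are cyclically consecutive. Along a boundary curve, the third label thus moves by one step in this cycle at each vertex. By Step 1, no step occurs twice on $\partial F$. Hence $\partial F$ is a single curve, made of six edges of types $1,2,3,1,2,3$.

By \eqref{mono} with $d=\one$ and $\ell(v)=\one\cdot v$, the surface $F$ projects injectively along $\one$, so it is a disc. Its Gauss map is nonconstant, hence open in the interior. It takes values in $T$, and winds $\partial F$ twice around $\partial T$. So $F$ is a capillary hexagon. The list above also shows that the faces $F_{\one-2e_i}$ are nonempty. Repeating the argument, each of the eight faces $F_u$ is a capillary hexagon, up to changes of sign of the coordinates.

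\smallskip
\emph{Step 3: reflections.} The faces $F$ and $F_{\one-2e_i}$ share an edge of type $i$. Let $F'$ be the mirror image of $F_{\one-2e_i}$ in the plane of this edge. Then $F$ and $F'$ are capillary hexagons with a common side and the same normal along it. By \eqref{kernel}, this side determines $c\,G_\tau$ on $C_i$, hence $c$ and $\tau$. So $F'$ is a translate of $F$. The two sides of type $i$ have opposite velocities $X_\theta$ and are not translates of each other, so $F'=F$.

The edges of $F$ with odd third label are three alternate sides. By Proposition \ref{hexagons}, their planes meet at the lowest or the highest corner of the box of $F$. Repeating the reflection argument, the faces $F_u$ are the eight images of $F$ under the group generated by the reflections in these planes. They are thus the curved faces of a translate of $K(F)$. The other faces of $D$ are planar and are bounded by edges of the $F_u$, so $D$ is this translate.

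Finally, $F_u=F_{-u}+Au$, while the centres of these two faces differ by $\diag(a)u$. Hence $A=\diag(a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After a rotation we may assume that $A$ is upper triangular with positive diagonal $a$, and still close to the identity. Then $a_1a_2a_3=1$ and $\tr A^{-1}=B(a)$. We may also assume $\Per(D)<\infty$. Let $\Sigma$ be the hexagon given by Proposition \ref{twophase}. By Proposition \ref{key}, Lemma \ref{steiner} and \eqref{percell},
\[
\Per(D)\ge4B(a)+\Per_h(E_D)\ge4B(a)+8\int_\Sigma\psi(\nu)\,d\HH^2=\Per(K(\Sigma)).
\]
By Lemma \ref{cube}, the parameter $\tau$ of $\Sigma$ tends to $0$ as $a\to\one$. Since $|K(\Sigma)|=|K|=4$, Lemma \ref{localmin} gives $\Per(K(\Sigma))\ge\Per(K)$ if $\mathcal U$ is small enough.

Suppose that $\Per(D)=\Per(K)$. Then $D$ is isoperimetric for $A\Gamma$, and equality holds in \eqref{eqkey}. By Proposition \ref{rigid}, $A=\diag(a)$ and $D$ is a translate of $K(\Sigma')$, where $\Sigma'$ is a capillary hexagon whose box has edges $a_1,a_2,a_3$. By Lemmas \ref{cube} and \ref{localmin}, its parameter is $\tau=0$. Hence $a=\one$ and $D$ is a translate of $K$. The converse is obvious.
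\end{proof}

\begin{thebibliography}{99}

\bibitem{afp} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{brakke} K. A. Brakke, \emph{Minimal cones on hypercubes}, J. Geom. Anal. 1 (1991), 329--338.

\bibitem{cn} A. Cesaroni, M. Novaga, \emph{Periodic partitions with minimal perimeter}, arXiv:2212.11545.

\bibitem{cn2} A. Cesaroni, M. Novaga, \emph{Minimal periodic foams with equal cells}, arXiv:2302.07112.

\bibitem{cn3} A. Cesaroni, M. Novaga, \emph{Local minimality of the truncated octahedron for the isoperimetric problem on parallelohedra}, arXiv:2603.27221.

\bibitem{cn4} A. Cesaroni, M. Novaga, \emph{The truncated octahedron minimizes surface area among parallelohedra of equal volume}, arXiv:2609.02384.

\bibitem{choe} J. Choe, \emph{On the existence and regularity of fundamental domains with least boundary area}, J. Differential Geom. 29 (1989), 623--663.

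\bibitem{hales} T. C. Hales, \emph{The honeycomb conjecture}, Discrete Comput. Geom. 25 (2001), 1--22.

\bibitem{hs} T. Hales, L. Song, \emph{The truncated octahedral conjecture}, arXiv:2609.00997.

\bibitem{hw} P. Hartman, A. Wintner, \emph{On the local behavior of solutions of non-parabolic partial differential equations}, Amer. J. Math. 75 (1953), 449--476.

\bibitem{ks} R. Kusner, J. M. Sullivan, \emph{Comparing the Weaire--Phelan equal-volume foam to Kelvin's foam}, Forma 11 (1996), 233--242.

\bibitem{lm} G. Lawlor, F. Morgan, \emph{Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms}, Pacific J. Math. 166 (1994), 55--83.

\bibitem{mnpr} B. Martelli, M. Novaga, A. Pluda, S. Riolo, \emph{Spines of minimal length}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 17 (2017), 1067--1090.

\bibitem{nitsche} J. C. C. Nitsche, \emph{Lectures on minimal surfaces}, Vol. 1, Cambridge University Press, 1989.

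\bibitem{ns} M. Novaga, L. Song, \emph{The isoperimetric problem for four-dimensional parallelohedra}, arXiv:2610.01653.

\bibitem{ssa} R. Schoen, L. Simon, F. J. Almgren, \emph{Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals}, Acta Math. 139 (1977), 217--265.

\bibitem{song} L. Song, \emph{Local stability for the truncated octahedral conjecture}, arXiv:2609.03093.

\bibitem{taylor} J. E. Taylor, \emph{The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces}, Ann. of Math. (2) 103 (1976), 489--539.

\bibitem{kelvin} W. Thomson (Lord Kelvin), \emph{On the division of space with minimum partitional area}, Acta Math. 11 (1887), 121--134.

\bibitem{wp} D. Weaire, R. Phelan, \emph{A counter-example to Kelvin's conjecture on minimal surfaces}, Philos. Mag. Lett. 69 (1994), 107--110.

\end{thebibliography}

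\end{document}
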